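\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist{topsep=2pt,itemsep=1pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Pe}{P_{\mathrm{e}}}
\newcommand{\unif}{\mathrm{unif}}
\newcommand{\Arikan}{Ar\i kan}

\title{\textbf{Polar codes from a single kernel with the optimal\\ tradeoff between error and gap to capacity}}
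\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for any $\beta,\rho>0$ with $\beta+2\rho<1$, the Kronecker powers of one fixed matrix over $\F_q$ give polar codes of length $N$ with failure probability $\exp(-N^\beta)$ and gap to capacity $N^{-\rho}$, on every discrete memoryless channel with at most $q$ inputs. Almost every large invertible matrix works. No code achieves $\beta+2\rho>1$ on a channel of positive dispersion. B\l asiok, Guruswami and Sudan obtained an unspecified $\rho>0$ from a fixed matrix. For general channels the full range was previously reached only by varying the kernel with the synthetic channel, and the best scaling exponent known for a single kernel was about $3$.

We also determine how close a kernel of given size can come to the limit. On every nontrivial binary-input symmetric channel, the best scaling exponent of a $k\times k$ kernel is $2+(4\ln c_*+o(1))/\ln k$, where $c_*\approx1.6147$ is a Gaussian integral, and no kernel of any size attains $2$. Finally, for every binary kernel we find the exact tradeoff between $\beta$ and $\rho$ in terms of its scaling exponent and its partial distances.
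\end{abstract}

\section{Introduction}

Polar codes \cite{Arikan} are built from the Kronecker powers of a small matrix, the \emph{kernel}, and are encoded and decoded in time $O(N\log N)$. B\l asiok, Guruswami and Sudan \cite{BGS} proved that every mixing kernel over a prime field achieves failure probability $\exp(-N^\beta)$ at a block length polynomial in the inverse of the gap to capacity. Their theorem allows every $\beta$ below the limiting error exponent of the kernel, but it leaves the degree of the polynomial unspecified.

This paper is about that degree. Random codes achieve degree $2/(1-\beta)$. We show that a single kernel, chosen without reference to the channel, comes arbitrarily close to this value. For binary inputs we show that no kernel reaches it, and we compute the shortfall.

\subsection{Background}

Say that a family of codes \emph{achieves} $(\beta,\rho)$ if its codes of length $N$ have failure probability at most $\exp(-N^\beta)$ and rate within $N^{-\rho}$ of capacity. On a channel of positive dispersion this forces $\beta+2\rho\le1$ \cite{AW}. When little is required of the failure probability, the best value of $1/\rho$ is called the \emph{scaling exponent}.

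For a fixed kernel, the supremum of the achievable $\beta$ is determined by its partial distances \cite{KSU,MT}. The scaling exponent was shown to be finite for \Arikan's kernel in \cite{GX,HAU}, and for all mixing kernels over prime fields in \cite{BGNRS}. The two regimes were combined in \cite{GX,MHU} for \Arikan's kernel and in \cite{BGS} in general. Wang and Duursma \cite{WD18} (see also \cite{Wang}) then gave an explicit achievable region, in terms of the partial distances and a bound on the scaling exponent.

Scaling exponents near $2$ were first obtained on erasure channels, by Pfister and Urbanke \cite{PU} for large alphabets and by Fazeli, Hassani, Mondelli and Vardy \cite{FHMV} for the binary alphabet. Guruswami, Riazanov and Ye \cite{GRY} extended this to all binary-input symmetric channels. Wang and Duursma \cite{WD21} achieved the whole region $\beta+2\rho<1$ on all discrete memoryless channels. These last two constructions use \emph{dynamic} kernels: each synthetic channel in the recursion gets a kernel chosen for it. The authors of \cite{GRY} left open whether one kernel can serve all channels, and whether the codes of \cite{WD21} have a polynomial-time construction. Wang and Guruswami \cite{WG} showed that $O(k^{3/\mu-1})$ kernels of size $k$ suffice for scaling exponent $\mu$. In their analysis one kernel approaches $\mu=3$, and about $\sqrt k$ kernels are used to approach $\mu=2$.

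\subsection{Our results}

Let $Q$ be the tail function of a standard Gaussian. Let $h_q$ be the $q$-ary entropy function, with inverse $h_q^{-1}:[0,1]\to[0,1-1/q]$. Put
\[
c_*=\int_{-\infty}^{\infty}\sqrt{Q(z)(1-Q(z))}\,dz\approx1.6147,
\qquad
\gamma_q=\int_0^1\frac{dx}{\sqrt{h_q^{-1}(x)}},
\]
so that $\gamma_2=4\log_2(1+\sqrt2)$, and put
\begin{equation}\label{eq:rhok}
\rho_k(\beta)=\frac{1-\beta}{2}-\frac{(1-\beta)\ln c_*+\beta\ln\gamma_q}{\ln k}.
\end{equation}
We prove the following.
\begin{enumerate}
\item All but a $2/k$ fraction of the invertible $k\times k$ matrices over $\F_q$ achieve $(\beta,\rho_k(\beta)-o(1/\ln k))$, for all $\beta\in(0,1)$ and all channels with at most $q$ inputs simultaneously. The information set can be computed in polynomial time (Theorem~\ref{thm:main}).
\item On every nontrivial binary-input symmetric channel, the best scaling exponent of a $k\times k$ kernel is $2+(4\ln c_*+o(1))/\ln k$. The lower bound also applies to dynamic kernels, so they do not improve even the second term. No kernel attains the line $\beta+2\rho=1$, and for almost all kernels \eqref{eq:rhok} is exact up to $o(1/\ln k)$ (Theorems~\ref{thm:lower} and~\ref{thm:optimal}).
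\item For every binary kernel and every such channel, the optimal degree of the polynomial in the theorem of \cite{BGS} is given by a formula in the scaling exponent and the partial distances (Theorem~\ref{thm:tradeoff}). The formula describes the achievable region of \cite{WD18}; the new part is the converse.
\end{enumerate}

The constant $c_*$ was found by Pfister and Urbanke \cite{PU}, through a heuristic Gaussian approximation for Reed--Solomon kernels on erasure channels. Our results show that it governs general channels as well.

Our converses concern successive cancellation decoding, and they cover binary inputs and $q$-ary erasure channels only. For $\beta>0$ we determine the $1/\ln k$ term for a typical kernel but not for the best one. The obstacle is the question of whether binary linear codes can beat the Gilbert--Varshamov bound (see the end of Section~\ref{sec:lift}).

\subsection{Techniques}

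As in \cite{BGNRS,BGS}, we analyze one step of the \Arikan\ martingale and then lift to a global statement. The difficulty with a single kernel is that there are too many channels for a union bound. We avoid it by imposing a condition on the matrix alone: the nested codes that it defines, and their duals, should contain at most a polynomial factor more words of each type than a random code does. Since memoryless channels are invariant under permutations of the coordinates, such codes inherit the bounds for random codes on every channel. This idea is due to Shulman and Feder \cite{SF} for decoding. Its dual form, for privacy amplification, appears in the work of Tsurumaru and Hayashi \cite{TH}.

Let $S$ be the total surprisal of $k$ channel inputs given the outputs. We show that for such a matrix the $i$-th synthetic channel is close to an \emph{erasure} channel with erasure probability $\Pr[S>i]$. An erasure channel with erasure probability $x$ has surprisal variance $x(1-x)$. By the central limit theorem, one step therefore multiplies the average standard deviation of the surprisal by about $c_*/\sqrt k$. We use this standard deviation, with a small correction, as a potential function, in place of the functions of entropy or Bhattacharyya parameter used in \cite{HAU,MHU,GRY}.

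For the lower bound, we show that the profile $\Pr[S>i]$ nearly minimizes the sum of any concave function of the synthetic entropies, over all matrices. Finally, we obtain the tradeoff with the failure probability by cutting each path of the martingale where it enters a neighborhood of zero. The last entrance gives achievability, and a first entrance gives the converse.

\section{Main Definitions and Results}

Throughout, $q$ is a fixed prime power, and entropies and rates are to base $q$. The letters $C,c$ denote positive constants that depend only on $q$ and may change from line to line. We write $h(p)$ for the entropy of a distribution $p$ on $\F_q$.

\subsection{Martingales and Polarization}

\begin{definition}[Source]
A \emph{source} is a pair $W=(U,A)$ of random variables, where $U\in\F_q$ and $A$ takes finitely many values. Its \emph{posterior} is the random distribution $p=\Pr[U=\cdot\mid A]$, and its \emph{surprisal} is $\imath=-\log_q p(U)$. We put
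\begin{gather*}
H(W)=\E\imath,\qquad \nu(W)=H(W)(1-H(W)),\qquad \sigma(W)^2=\operatorname{Var}\imath,\\
\Pe(W)=\E[1-\max_x p(x)],\qquad
Z_d(W)=\E\sum_x\sqrt{p(x)p(x+d)},\qquad Z(W)=\max_{d\ne0}Z_d(W).
\end{gather*}
We call $W$ \emph{nontrivial} if $0<H(W)<1$, and an \emph{erasure source} if $p$ is always a point mass or uniform. We call $W$ \emph{regular} if $q=2$ or $W$ is an erasure source.
\end{definition}

\begin{definition}[\Arikan\ martingale]
Let $M\in\F_q^{k\times k}$ be invertible, with $k\ge2$. Take $k$ independent copies $(U_j,A_j)$ of $W$, and let $\bV=\bU M$. The \emph{children} of $W$ are the sources $W_i=(V_i,(\bV_{<i},\bA))$ for $i\in[k]$. Iterating gives a $k$-ary tree of sources $W_{i_1\dots i_t}$. For independent uniform $i_1,i_2,\ldots\in[k]$, the \emph{\Arikan\ martingale} is $X_t=H(W_{i_1\dots i_t})$.
\end{definition}

The chain rule gives $\sum_iH(W_i)=kH(W)$. So $X_t$ is a martingale, and
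\begin{equation}\label{eq:step}
H(W_i)\le kH(W),\qquad 1-H(W_i)\le k(1-H(W)).
\end{equation}
The sources at depth $t$ are, up to relabeling of the side information, the children of $W$ under $M^{\otimes t}$, taken in lexicographic order \cite{BGNRS,BGS}. We measure the speed of polarization by
\[
a_t=\E[X_t(1-X_t)],\qquad \rho_0(M,W)=\liminf_{t\to\infty}\Big(-\frac1t\log_ka_t\Big),
\]
and we call $1/\rho_0(M,W)$ the \emph{scaling exponent}.

\subsection{Matrix Polarization}

For $0\le i\le k$ let $K_i=\{y\in\F_q^k:(yM)_{\le i}=0\}$. Its dual $K_i^\perp$ is the span of the first $i$ columns of $M$. For $i\in[k]$, the \emph{partial distance} $D_i$ is the least Hamming weight in $K_{i-1}\setminus K_i$, and $D_i'$ is the minimum distance of $K_i^\perp$. A \emph{type class} is an orbit of $\F_q^k$ under permutations of the coordinates.

\begin{definition}[Flat matrix]
Let $B=(k+1)^{q+1}$. An invertible $M\in\F_q^{k\times k}$ is \emph{flat} if, for every $i$ and every type class $\cT\ne\{0\}$,
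\[
|K_i\cap\cT|\le Bq^{-i}|\cT|\qquad\text{and}\qquad|K_i^\perp\cap\cT|\le Bq^{i-k}|\cT|.
\]
\end{definition}

Flatness can be checked in time $q^{O(k)}$, and it is typical.

\begin{lemma}\label{lem:random}
All but a $2/k$ fraction of the invertible $k\times k$ matrices are flat.
\end{lemma}

Our two structural results say that flat matrices polarize every source quickly, and that no matrix does better.

\begin{theorem}\label{thm:upper}
Let $\eta\in(0,1)$ and $k\ge k_0(q,\eta)$. For every flat $M\in\F_q^{k\times k}$, every source $W$ and every $t$,
\[
a_t\le\frac C\eta\left(\frac{c_*+\eta}{\sqrt k}\right)^t.
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\eta\in(0,1)$ and $k\ge k_0(q,\eta)$. There is $\Gamma=\Gamma(\eta)$ such that for every invertible $M\in\F_q^{k\times k}$, every regular source $W$ and every $t$,
\[
a_t\ge\frac{\nu(W)}\Gamma\left(\frac{c_*-\eta}{\sqrt k}\right)^t.
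\]
The same holds if each node of the tree uses its own invertible $k\times k$ matrix.
\end{theorem}

\begin{corollary}\label{cor:strict}
For every invertible $M$ of any size $k\ge2$ and every nontrivial regular $W$, we have $\rho_0(M,W)<1/2$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:lower} with $\eta=1/2$ to $M^{\otimes s}$, for a large $s$. This gives $\rho_0(M,W)\le\frac12-\frac{\ln(c_*-1/2)}{s\ln k}$, and $c_*-1/2>1$.
\end{proof}

\subsection{Implications for polar codes}\label{sec:codes}

We identify a symmetric channel with the source $W$ formed by a uniform input and the corresponding output. Its capacity is $1-H(W)$. The polar code of length $N=k^t$ with \emph{information set} $\cI\subseteq[k]^t$ transmits $\bV(M^{-1})^{\otimes t}$. Here $\bV_{\cI}$ is the message, and the other coordinates of $\bV$ form a uniformly random shift known to the decoder. The failure probability is averaged over the message, the shift and the noise, so some fixed shift does at least as well.

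The successive cancellation decoder guesses the coordinates in $\cI$ in order, each by its most likely value given the output and the earlier coordinates. It takes $O(N\log N)$ operations, as does the encoder \cite{Arikan,KSU}. It fails exactly when some guess would be wrong given the true earlier coordinates. Hence
\begin{equation}\label{eq:sc}
\max_{\bi\in\cI}\Pe(W_\bi)\le\Pr[\text{failure}]\le\sum_{\bi\in\cI}\Pe(W_\bi).
\end{equation}
With $\bi=(i_1,\dots,i_t)$ uniform, the gap to capacity is
\begin{equation}\label{eq:gap}
1-H(W)-|\cI|/N=\E[(1-X_t)\one_{\bi\notin\cI}]-\E[X_t\one_{\bi\in\cI}].
\end{equation}
This is at least $a_t-2\E[X_t\one_{\bi\in\cI}]$. Since $H\le C\sqrt{\Pe}$ (Lemma~\ref{lem:basic}), every polar code with failure probability at most $N^{-2}$ has gap at least $a_t-C/N$. So lower bounds on $a_t$ are lower bounds on the gap.

For $\beta\in(0,1)$, let $\rho(M,W,\beta)$ be the supremum of those $\rho$ such that, for all large $t$, some $\cI$ gives failure probability at most $\exp(-N^\beta)$ and gap at most $N^{-\rho}$. The optimal degree of the polynomial in \cite{BGS} is thus $1/\rho(M,W,\beta)$.

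\begin{theorem}[Tradeoff for an arbitrary kernel]\label{thm:tradeoff}
Let $M$ be invertible, and put $\Lambda(\theta)=-\log_k\big(\frac1k\sum_iD_i^{-\theta}\big)$. For every symmetric channel $W$ and every $\beta\in(0,1)$,
\[
\rho(M,W,\beta)\ \ge\ \sup_{\theta\ge0}\Big(\min\{\rho_0(M,W),\Lambda(\theta)\}-\theta\beta\Big).
\]
Equality holds if $W$ is nontrivial and regular.
\end{theorem}

\begin{theorem}[One kernel for all channels]\label{thm:main}
Let $\eta\in(0,1)$ and $k\ge k_0(q,\eta)$, let $M\in\F_q^{k\times k}$ be flat, and let $\beta\in(0,1)$. There is $N_0$ such that, for every discrete memoryless channel with at most $q$ inputs and every $N=k^t\ge N_0$, there is a polar code built on $M^{\otimes t}$ with failure probability at most $\exp(-N^\beta)$ and rate at least
\[
\mathrm{Capacity}-N^{-\rho_k(\beta)+\eta/\ln k}.
\]
Encoding and decoding take $O(N\log N)$ operations. Given the channel and an optimal input distribution, the information set can be computed deterministically with $N^{O(1)}$ arithmetic operations. The implied constants depend on $k$ and $q$.
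\end{theorem}

For a symmetric channel this is the affine code described above. In general we use the input shaping of Honda and Yamamoto \cite{HY}. Its shared randomness, like the shift, can be fixed by averaging; the time bound does not include this step. Since $\rho_k(\beta)\to(1-\beta)/2$ as $k\to\infty$, the theorem covers every pair with $\beta+2\rho<1$.

\begin{theorem}[Optimality]\label{thm:optimal}
Let $q=2$, and let $W$ range over the nontrivial symmetric channels. The error terms below are uniform in $W$ as $k\to\infty$.
\begin{enumerate}[(a)]
\item Every invertible $M$ has $\rho(M,W,\beta)\le(1-\beta)\rho_0(M,W)<(1-\beta)/2$.
\item The least scaling exponent of a $k\times k$ kernel on $W$ is $2+(4\ln c_*+o(1))/\ln k$. Every flat kernel has a scaling exponent of this form.
\item Fix $\beta\in(0,1)$. With probability $1-o(1)$, a uniformly random invertible $M$ satisfies $\rho(M,W,\beta)=\rho_k(\beta)+o(1/\ln k)$ for all $W$.
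\end{enumerate}
\end{theorem}

We prove Lemma~\ref{lem:random} and Theorems~\ref{thm:upper} and~\ref{thm:lower} in Section~\ref{sec:structure}, and the last three theorems in Section~\ref{sec:lift}. The appendices contain the routine estimates, Lemmas~\ref{lem:suction} and~\ref{lem:basic}.

\section{Structural analysis of matrices}\label{sec:structure}

In this section $H,\nu,\sigma$ refer to $W$, and $H_i=H(W_i)$. Let $P(x)=\prod_j\Pr[U_j=x_j\mid A_j]$ be the posterior of $\bU$ given $\bA$, and let $S=-\log_qP(\bU)$. Thus $S$ is a sum of $k$ independent copies of $\imath$.

Fix a nontrivial additive character $\chi$ of $\F_q$, and put $\widehat F(y)=\sum_xF(x)\chi(\langle x,y\rangle)$. Suppose that $F\ge0$ has total mass $\alpha$, and let $\pi$ be its image under $x\mapsto(xM)_{\le i}$. Cauchy--Schwarz and Parseval's identity give
\begin{equation}\label{eq:parseval}
\|\pi-\alpha\cdot\unif\|_1^2\le q^i\sum_{v\in\F_q^i}\big(\pi(v)-\alpha q^{-i}\big)^2=\sum_{y\in K_i^\perp\setminus\{0\}}|\widehat F(y)|^2.
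\end{equation}

\subsection{Flat matrices and their distances}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
For a uniformly random invertible $M$, each of $K_i$ and $K_i^\perp$ is a uniformly random subspace of its dimension. So a nonzero vector lies in $K_i$ with probability at most $q^{-i}$, and in $K_i^\perp$ with probability at most $q^{i-k}$. By Markov's inequality, each constraint fails with probability at most $1/B$. The constraints with $i=0$ always hold, and there are at most $2k(k+1)^{q-1}$ others.
\end{proof}

If $M$ is flat and $F\ge0$ is constant on type classes, then
\begin{equation}\label{eq:average}
\sum_{y\in K_i\setminus\{0\}}F(y)\le Bq^{-i}\sum_yF(y),\qquad
\sum_{y\in K_i^\perp\setminus\{0\}}F(y)\le Bq^{i-k}\sum_yF(y).
\end{equation}

Let $G(\theta)=\int_0^1h_q^{-1}(x)^{-\theta}dx$. Since $h_q^{-1}(x)\ge cx^{4/3}$, the function $G$ is finite and Lipschitz on $[0,2/3]$. Also $G\ge1$ and $G(1/2)=\gamma_q$.

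\begin{lemma}\label{lem:distance}
The following hold as $k\to\infty$, uniformly for $\theta\in[0,2/3]$.
\begin{enumerate}[(a)]
\item If $M$ is flat, then $D_i\ge17$ for all but $O(\log k)$ indices, and $\frac1k\sum_i(k/D_i)^\theta\le G(\theta)+o(1)$. The same holds for the $D_i'$.
\item If $q=2$ and $M$ is uniformly random, then with probability $1-o(1)$ we have $\frac1k\sum_i(k/D_i)^\theta\ge G(\theta)-o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The type class of a word of weight $d$ has at most $q^{kh_q(d/k)}$ elements. If $K_{i-1}$ or $K_{k+1-i}^\perp$ contains such a word with $d>0$, flatness gives $1\le Bq^{1-i}q^{kh_q(d/k)}$. Hence, for $i\ge2+\log_qB$,
\[
D_i,\ D'_{k+1-i}\ \ge\ k\,h_q^{-1}\Big(\frac{i-1-\log_qB}k\Big).
\]
The first claim follows because $kh_q(17/k)=O(\log k)$. For the second, these indices contribute at most $G(\theta)$, by monotonicity of the integrand. Each of the other $O(\log k)$ indices contributes at most $k^{-1/3}$.

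(b) For distinct nonzero $y,y'$, the pair $(yM,y'M)$ is uniform among pairs of distinct nonzero vectors. So the events $\{y\in K_{i-1}\setminus K_i\}$, for $y\ne0$, have probability at least $2^{-i}$ and are pairwise negatively correlated. Chebyshev's inequality gives $\Pr[D_i>d]\le2^i/\binom kd$. Hence for each fixed $\eps>0$, with probability $1-o(1)$, we have $D_i\le\lceil kh_2^{-1}(i/k+\eps)\rceil$ for all $i\le(1-2\eps)k$. Compare the sum with the integral and let $\eps\to0$.
\end{proof}

\subsection{The children are nearly erasure sources}

For a source with posterior $p$, let $r=\E[h(p)(1-h(p))]$. This vanishes exactly for erasure sources.

\begin{lemma}\label{lem:threshold}
There is $\Delta\le C\log k$ such that for every flat $M$, every source $W$ and every $i\in[k]$,
\begin{gather*}
\Pr[S\ge i+\Delta]-k^{-10}\ \le\ H_i\ \le\ \Pr[S>i-\Delta]+k^{-10},\\
r(W_i)\le\Pr[|S-i|<\Delta]+3k^{-10}.
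\end{gather*}
\end{lemma}
\begin{proof}
Put $\eps=Bq^{1-\Delta}$. Let $Y$ be the entropy of the posterior of $V_i$ given $(\bV_{<i},\bA)$, so that $H_i=\E Y$.

\emph{Upper bound.} The list $\cL=\{x:P(x)\ge q^{\Delta-i}\}$ is determined by $\bA$ and has at most $q^{i-\Delta}$ elements. Let $\cE$ be the event that no $x\in\cL$ has $(xM)_{<i}=\bV_{<i}$. This event is determined by $(\bV_{<i},\bA)$, and it implies $\bU\notin\cL$. So $\Pr[\cE]\le\Pr[S>i-\Delta]$.

Outside $\cE$, choose such an $x$ and guess that $V_i=(xM)_i$. A wrong guess implies that $\bU+y\in\cL$ for some nonzero $y\in K_{i-1}$. The function $F(y)=\Pr[\bU+y\in\cL]$ is constant on type classes, because the pairs $(U_j,A_j)$ are i.i.d. Moreover $\sum_yF(y)=\E|\cL|\le q^{i-\Delta}$. By \eqref{eq:average}, a wrong guess is made with probability at most $\eps$. The bound $h(p)\le C\sqrt{1-\max p}$ and Jensen's inequality now give
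\[
\E[Y\one_{\cE^c}]\le C\sqrt\eps,\qquad\text{and so}\qquad H_i\le\Pr[\cE]+C\sqrt\eps.
\]

\emph{Lower bound.} Let $P'(x)=P(x)\one[P(x)\le q^{-i-\Delta}]$. Its mass $\alpha$ satisfies $\E\alpha=\Pr[S\ge i+\Delta]$. Let $\pi,\pi'$ be the images of $P,P'$ under $x\mapsto(xM)_{\le i}$. The function $F(y)=\E|\widehat{P'}(y)|^2$ is constant on type classes, and
\[
\sum_yF(y)=q^k\E\sum_xP'(x)^2\le q^{k-i-\Delta}.
\]
By \eqref{eq:parseval} and \eqref{eq:average}, $\E\|\pi'-\alpha\cdot\unif\|_1^2\le\eps$. Concavity gives $h(p)\ge q\min_up(u)$ for every $p$. Since $\pi\ge\pi'$, we obtain
\[
H_i\ge\E\sum_{v\in\F_q^{i-1}}q\min_{u\in\F_q}\pi'(v,u)
\ge\E\big[\alpha-q\|\pi'-\alpha\cdot\unif\|_1\big]
\ge\Pr[S\ge i+\Delta]-q\sqrt\eps.
\]

Choose $\Delta\le C\log k$ so that both $C\sqrt\eps$ and $q\sqrt\eps$ are at most $k^{-10}$. The last claim follows from
\[
r(W_i)\le\E[Y\one_{\cE^c}]+\E[(1-Y)\one_\cE]=2\E[Y\one_{\cE^c}]+\Pr[\cE]-H_i.\qedhere
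\]
\end{proof}

\subsection{Fast polarization for all flat matrices}

Let $g(W)=\nu(W)^{1/10}$ and $c_1=\int(Q(z)(1-Q(z)))^{1/10}dz$.

\begin{lemma}\label{lem:contract}
Uniformly over flat $M$ and sources $W$, as $k\to\infty$,
\[
\frac1{\sqrt k}\sum_i\sigma(W_i)\le c_*\sigma(W)+o(1)\,g(W),\qquad
\frac1{\sqrt k}\sum_ig(W_i)\le c_1\sigma(W)+o(1)\,g(W).
\]
\end{lemma}
\begin{proof}
It suffices to show that every sequence of triples $(k,M,W)$ with $k\to\infty$ has a subsequence along which the bounds hold. So we may assume that one of the three cases below holds throughout. Write $g=g(W)$. By Lemma~\ref{lem:basic}(b), $\sigma(W_i)\le Cg(W_i)$. In the first two cases we show that $\sum_ig(W_i)\le o(\sqrt k)\,g$, which gives both bounds.

\emph{Case 1: $\nu\le k^{-4}$.} Suppose first that $H\le1/2$, so that $H\le2k^{-4}$. Then $2qkZ(W)\le Ck\sqrt H\le CH^{1/4}$. If $D_i\ge17$, Lemma~\ref{lem:suction}(a) gives, for large $k$,
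\[
H_i\le CZ(W_i)\le CH^{17/4}\le k^{-10}H.
\]
If $H>1/2$, Lemma~\ref{lem:suction}(b) gives in the same way $1-H_i\le k^{-10}(1-H)$ whenever $D_i'\ge17$. In both situations only $O(\log k)$ indices remain, by Lemma~\ref{lem:distance}(a), and they satisfy $\nu(W_i)\le2k\nu$ by \eqref{eq:step}. Hence $\sum_ig(W_i)\le C(1+k^{1/10}\log k)\,g$.

For the other two cases put $w=1+\sqrt{k\sigma}$. Lemmas~\ref{lem:threshold} and~\ref{lem:basic}(c), with $\nu(W_i)\le\min\{H_i,1-H_i\}$, give
\begin{equation}\label{eq:envelope}
g(W_i)\le C\exp\Big(-\frac{(|i-kH|-\Delta)_+}{80w}\Big)+\frac1k.
\end{equation}

\emph{Case 2: $\nu>k^{-4}$ and $\sigma\to0$.} Summing \eqref{eq:envelope} gives $\sum_ig(W_i)\le C(\log k+\sqrt{k\sigma})$. The first term is $o(\sqrt k)\,g$ because $g>k^{-2/5}$. So is the second, because $\sigma\le C\nu^{1/4}$ implies $\sqrt\sigma\le C\sigma^{1/10}g$.

\emph{Case 3: $\sigma$ tends to a positive limit.} Now $g\ge c\sigma^{2/5}$ is bounded away from zero, so additive errors $o(\sqrt k)$ in the sums are allowed. Fix $R>1$. Since $w\le C\sqrt k$, the bound \eqref{eq:envelope} shows that the indices with $|i-kH|>R\sqrt k$ contribute at most $C(e^{-cR}\sqrt k+1)$ to either sum.

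For the remaining indices put $z_i=(i-kH)/(\sigma\sqrt k)$. We have $\Delta=o(\sigma\sqrt k)$, so Lemma~\ref{lem:threshold} and the Berry--Esseen bound give, uniformly in $i$,
\[
H_i=Q(z_i)+o(1),\qquad r(W_i)=o(1).
\]
By Lemma~\ref{lem:basic}(d), $\sigma(W_i)^2=Q(z_i)(1-Q(z_i))+o(1)$. The points $z_i$ have spacing $1/(\sigma\sqrt k)$. Comparing Riemann sums with integrals, these indices contribute at most $c_*\sigma\sqrt k+o(\sqrt k)$ to the first sum and at most $c_1\sigma\sqrt k+o(\sqrt k)$ to the second. Let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\Phi=\sigma+(\eta/c_1)g$. For $k\ge k_0(q,\eta)$, Lemma~\ref{lem:contract} gives, for every source $W$,
\[
\frac1k\sum_i\Phi(W_i)\le\frac{(c_*+\eta)\sigma(W)+(\eta/c_1)g(W)}{\sqrt k}\le\frac{c_*+\eta}{\sqrt k}\,\Phi(W).
\]
Iterate this $t$ times, and use $\nu\le g\le c_1\Phi/\eta$ and $\Phi\le C$.
\end{proof}

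\subsection{No matrix polarizes faster}

\begin{lemma}\label{lem:profile}
Let $M$ be any invertible matrix and $W$ any source.
\begin{enumerate}[(a)]
\item If $f$ is concave on $[0,1]$, vanishes at both endpoints and has finite derivatives there, then
\[
\sum_if(H_i)\ge\int_{-\infty}^\infty f(\Pr[S>s])\,ds-2\big(f'(0)-f'(1)\big).
\]
\item The quantity $m=\sum_i\min\{H_i,1-H_i\}$ satisfies $\E|S-kH|\le2m+8\sqrt m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J\subseteq[k]$ and $j=|J|$. Let $\pi$ be the posterior of $\bV_J$ given $\bA$, and let $S_J=-\log_q\pi(\bV_J)$. Then $S_J\le S$, and $\sum_{i\in J}H_i\le H(\bV_J\mid\bA)=\E S_J$ by the chain rule. Therefore
\begin{equation}\label{eq:major}
\sum_{i\in J}H_i\le\E\min\{S,j\}+e_J,\qquad\text{where } e_J=\E(S_J-j)_+.
\end{equation}
From $\ln u\le u-1$ we get $e_J\le\frac1{\ln q}\E\sum_v(q^{-j}-\pi(v))_+$. The sum is the total variation distance from $\pi$ to uniform. By Pinsker's inequality and $j-H(\bV_J\mid\bA)\le\sum_{i\in J}(1-H_i)$,
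\begin{equation}\label{eq:eJ}
e_J\le2\min\Big\{1,\Big(\sum_{i\in J}(1-H_i)\Big)^{1/2}\Big\}.
\end{equation}

For $x\in(0,1)$ let $f_x(u)=\min\{(1-x)u,\,x(1-u)\}=(1-x)u-(u-x)_+$, and take $J=\{i:H_i>x\}$. By \eqref{eq:major} and $\sum_iH_i=\E S$,
\begin{align}
\sum_if_x(H_i)&\ge\E\big[(1-x)S-\min\{S,j\}+xj\big]-e_J\notag\\
&=(1-x)\E(S-j)_++x\E(j-S)_+-e_J.\label{eq:tent}
\end{align}
The first two terms add up to $\int_j^\infty(1-x)\Pr[S>s]\,ds+\int_{-\infty}^jx\Pr[S\le s]\,ds$, which is at least $\int f_x(\Pr[S>s])\,ds$. This proves (a) for $f_x$. A general $f$ is the integral of the $f_x$ against the nonnegative measure $-f''$, which has mass $f'(0)-f'(1)$. So (a) follows.

For (b), take $x=1/2$ in \eqref{eq:tent}. With \eqref{eq:eJ} this gives $\E|S-j|\le m+4\sqrt m$. Finally, $\E|S-\E S|\le2\E|S-j|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $\Gamma\ge2$ so large that the concave function
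\[
f(u)=\min\big\{\sqrt{u(1-u)},\ \Gamma u(1-u)\big\}
\]
satisfies $\int f(Q(z))\,dz>c_*-\eta$. Note that $\min\{u,1-u\}\le f(u)\le\Gamma u(1-u)$. We claim that for large $k$, every invertible $M$ and every regular $W$ satisfy
\begin{equation}\label{eq:expand}
\sum_if(H_i)\ge(c_*-\eta)\sqrt k\,f(H).
\end{equation}
Children of regular sources are regular, so iterating \eqref{eq:expand} proves the theorem, whatever matrix is used at each node.

Suppose that \eqref{eq:expand} fails along a sequence of triples $(k,M,W)$ with $k\to\infty$. Then $\nu>0$, and we may assume that $\nu$ converges. By Lemma~\ref{lem:basic}(e), $\sigma^2\ge\nu$.

First let the limit be positive. The Berry--Esseen bound and Fatou's lemma give
\[
\liminf\frac1{\sigma\sqrt k}\int f(\Pr[S>s])\,ds\ge\int f(Q(z))\,dz>c_*-\eta.
\]
Since $\sigma\ge\sqrt\nu\ge f(H)$, Lemma~\ref{lem:profile}(a) yields \eqref{eq:expand} for large $k$, a contradiction.

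Now let $\nu\to0$. We have $\sum_if(H_i)\ge m$ and $f(H)\le\Gamma\nu$, so it suffices to show that $m/(\nu\sqrt k)\to\infty$. If $k\nu\le1/4$, then by \eqref{eq:step} all the $H_i$ lie on the same side of $1/2$ as $H$. In that case $m=k\min\{H,1-H\}\ge k\nu$, as required.

Otherwise $k\sigma^2>1/4$. Splitting according to whether $|\imath-H|\le C\ln k$, and using Lemma~\ref{lem:basic}(b), we get
\[
\E(\imath-H)^4\le C\sigma^2\ln^2k+1/k\le C\sigma^2\ln^2k.
\]
Hence $T=S-kH$ has $\E T^2=k\sigma^2$ and $\E T^4\le3k^2\sigma^4+Ck\sigma^2\ln^2k$. By H\"older's inequality,
\[
\E|T|\ge\frac{(\E T^2)^{3/2}}{(\E T^4)^{1/2}}\ge c\min\Big\{\sqrt{k\nu},\frac{k\nu}{\ln k}\Big\}.
\]
Lemma~\ref{lem:profile}(b) gives $m\ge c\min\{\E|T|,(\E|T|)^2\}$. Since $k\nu>1/4$, it follows that $m\ge c\min\{\sqrt{k\nu},k\nu/\ln^2k\}$. Thus $m/(\nu\sqrt k)\ge c\min\{\nu^{-1/2},\sqrt k/\ln^2k\}\to\infty$.
\end{proof}

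\section{From the scaling exponent to the full tradeoff}\label{sec:lift}

\subsection{Selecting the information set}

The next lemma is a form of the interpolation argument of Wang and Duursma \cite{WD18}. It applies at either end of $[0,1]$, and it needs only rough estimates of the entropies. The \emph{leaves} are the nodes at depth $t$.

\begin{lemma}\label{lem:select}
Let $\psi$ be either $H$ or $1-H$, let $\zeta\in(0,1/2]$, and let $b_1,\dots,b_k>0$. Let $\ell$ be a function from sources to $[0,\infty]$ such that, for every source $W'$,
\[
\psi(W')\le\zeta\quad\Longrightarrow\quad\ell(W')\ge1\ \text{ and }\ \ell(W'_i)\ge b_i\,\ell(W')\text{ for all }i.
\]
Suppose that $\Gamma\ge1$, $\lambda\in(0,1]$ and $\theta\ge0$ satisfy $\frac1k\sum_ib_i^{-\theta}\le\lambda$ and $a_s\le\Gamma\lambda^s$ for all $s$. Then for every $t$ and every $L\ge1$ there is a set of leaves, all with $\ell\ge L$, of density at least
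\[
1-\psi(W)-\frac{4k\Gamma}{\zeta\lambda}(t+1)\lambda^tL^\theta.
\]
The set can be computed from estimates of the entropies of all nodes to within $\zeta/4$.
\end{lemma}
\begin{proof}
Call a node \emph{low} if its estimated value of $\psi$ is at most $3\zeta/4$. Low nodes have $\psi\le\zeta$, and the others have $\psi>\zeta/2$. For a low leaf $(i_1,\dots,i_t)$, let $s$ be the least depth from which all nodes on its path are low. Select the leaf if $b_{i_{s+1}}\cdots b_{i_t}\ge L$. By hypothesis, selected leaves have $\ell\ge L$.

Let $Y_s=\psi(W_{i_1\dots i_s})$ along a random path. Since $\E Y_t=\psi(W)$,
\[
\Pr[\text{not selected}]-\psi(W)\le\E[(1-Y_t)\one_{\text{not selected}}].
\]
Leaves that are not low contribute at most $2a_t/\zeta$ to the right side.

Next let $s\ge1$, and consider the event that the node at depth $s$ is low and its parent is not. On this event $Y_{s-1}>\zeta/2$, and \eqref{eq:step} gives $1-Y_{s-1}\ge(1-Y_s)/k\ge1/(2k)$. So the event has probability at most $4ka_{s-1}/\zeta$. It is independent of $i_{s+1},\dots,i_t$, and Markov's inequality gives
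\[
\Pr[b_{i_{s+1}}\cdots b_{i_t}<L]\le L^\theta\lambda^{t-s}.
\]
The last bound also covers $s=0$. The total is at most
\[
\frac{2\Gamma\lambda^t}\zeta+L^\theta\lambda^t+t\cdot\frac{4k\Gamma}\zeta L^\theta\lambda^{t-1},
\]
which gives the stated density.
\end{proof}

For every $\xi\in(0,1)$, Lemmas~\ref{lem:suction} and~\ref{lem:basic}(a) provide $\zeta=\zeta(q,k,\xi)>0$ such that the hypothesis on $\ell$ holds in each of the settings
\begin{align}
\psi&=H,&\ell&=\ln(1/Z),&b_i&=(1-\xi)D_i;\label{eq:lowend}\\
\psi&=1-H,&\ell&=\ln(1/(1-H)),&b_i&=(1-\xi)D'_i.\label{eq:highend}
\end{align}
Indeed, it is enough that $\psi\le\zeta$ force $\ell\ge\xi^{-1}\ln(Ck)$.

\subsection{The tradeoff for an arbitrary kernel}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Write $\rho_0=\rho_0(M,W)$, and let $R$ be the supremum in the statement.

\emph{Achievability.} The empty code shows that $\rho(M,W,\beta)\ge0$. Let $\theta\ge0$ and $0<\rho'<\min\{\rho_0,\Lambda(\theta)\}$, and put $\lambda=k^{-\rho'}$. For large $\Gamma$ and small $\xi$, Lemma~\ref{lem:select} applies in the setting \eqref{eq:lowend}. Take $L=3N^\beta$, and let $\cI$ be the selected set. By \eqref{eq:sc} and $\Pe\le qZ$, the failure probability is at most $qNe^{-L}\le\exp(-N^\beta)$ for large $N$. The gap is $O(tN^{\theta\beta-\rho'})$. Hence $\rho(M,W,\beta)\ge R$.

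\emph{Converse.} Let $W$ be nontrivial and regular, and let $t$ be large. Consider any code with failure probability at most $\exp(-N^\beta)$. Put $\ell_j=\ln(1/Z(W_{i_1\dots i_j}))$, and call a leaf \emph{bad} if $\ell_t\le N^\beta/3$. By \eqref{eq:sc} and Lemma~\ref{lem:basic}(a), both $Z$ and $H$ are at most $C\exp(-N^\beta/2)$ on $\cI$. So no bad leaf lies in $\cI$, and \eqref{eq:gap} gives
\begin{equation}\label{eq:gapbad}
\text{gap}\ge\E[(1-X_t)\one_{\text{bad}}]-C\exp(-N^\beta/2).
\end{equation}

Fix $s\le t$, and put
\[
p_{t-s}=\Pr\Big[D_{i_1}\cdots D_{i_{t-s}}\le\frac{N^\beta}{9k\ln N}\Big].
\]
Let $\tau$ be the first $j\in[s,t]$ with $X_j\le N^{-2}$, or $\tau=t$ if there is none. We claim that on the event $\{X_s>N^{-2}\}$,
\begin{equation}\label{eq:stop}
\E\big[(1-X_t)\one_{\text{bad}}\mid i_1,\dots,i_\tau\big]\ge\tfrac12p_{t-s}(1-X_\tau).
\end{equation}
Since $H\le CZ$, the inequality $X_j>N^{-2}$ implies $\ell_j\le3\ln N$. If $X_\tau>N^{-2}$, then $\tau=t$ and the leaf is bad, so \eqref{eq:stop} holds. Otherwise $\tau>s$ and $\ell_{\tau-1}\le3\ln N$. Lemma~\ref{lem:suction}(c) and $D_i\le k$ then give
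\[
\ell_t\le3k\ln N\cdot D_{i_{\tau+1}}\cdots D_{i_t}.
\]
The product has at most $t-s$ factors and every $D_i$ is at least $1$. So the leaf is bad with conditional probability at least $p_{t-s}$. Also $X_t\le NX_\tau\le1/2$ by \eqref{eq:step}. This proves \eqref{eq:stop}. By optional stopping,
\begin{equation}\label{eq:product}
\E[(1-X_t)\one_{\text{bad}}]\ge\tfrac12p_{t-s}\E[(1-X_s)\one_{X_s>N^{-2}}]\ge\tfrac12p_{t-s}(a_s-N^{-2}).
\end{equation}

It remains to choose $s$. By Corollary~\ref{cor:strict}, $\rho_0<1/2$. The function $\alpha\rho_0+(1-\alpha)\Lambda(\theta)-\theta\beta$ is affine in $\alpha\in[0,1]$ and concave in $\theta\ge0$. By the minimax theorem, some $\alpha\in[0,1]$ satisfies
\[
R=\alpha\rho_0+R',\qquad\text{where }R'=\sup_{\theta\ge0}\big((1-\alpha)\Lambda(\theta)-\theta\beta\big).
\]
If $\alpha=0$, take $s=0$ and let $t\to\infty$. Otherwise let $s$ run through a sequence along which $a_s=k^{-(\rho_0+o(1))s}$, and take $t=\lceil s/\alpha\rceil$. In both cases $a_s-N^{-2}=N^{-\alpha\rho_0+o(1)}$.

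If $\alpha=1$, then $p_{t-s}=1$ and $R'=0$. If $\alpha<1$, we use Cram\'er's theorem \cite{DZ} in the form
\[
\Pr[D_{i_1}\cdots D_{i_n}\le k^{yn}]=k^{-n(I(y)+o(1))},\qquad I(y)=\sup_{\theta\ge0}(\Lambda(\theta)-\theta y).
\]
This holds for all $y>0$, and $I$ is continuous there, because $D_1=1$. Taking $n=t-s$ and $y\to\beta/(1-\alpha)$ gives $p_{t-s}=N^{-R'+o(1)}$. By \eqref{eq:gapbad} and \eqref{eq:product}, the gap is at least $N^{-R-o(1)}$ for infinitely many $t$.
\end{proof}

\subsection{One kernel for all channels}

Put
\[
\theta_k=\frac12+\frac{\ln(\gamma_q/c_*)}{\ln k},\qquad\text{so that}\qquad\rho_k(\beta)=\frac12-\frac{\ln c_*}{\ln k}-\theta_k\beta.
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\lambda=(c_*+\eta)/\sqrt k$, $\xi=1/k$ and $L=3N^\beta$. In both settings \eqref{eq:lowend} and \eqref{eq:highend}, Lemma~\ref{lem:distance}(a) gives
\[
\frac1k\sum_ib_i^{-\theta_k}\le(\gamma_q+o(1))k^{-\theta_k}=\frac{c_*+o(1)}{\sqrt k}\le\lambda
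\]
for large $k$. By Theorem~\ref{thm:upper}, Lemma~\ref{lem:select} therefore applies to every source with $\Gamma=C/\eta$. Its loss term is
\[
\eps_N=O(t\lambda^tN^{\theta_k\beta})\le\tfrac12N^{-\rho_k(\beta)+\eta/\ln k}
\]
for $N\ge N_0$, since $\ln(1+\eta/c_*)<\eta$. Here $N_0$ does not depend on the source. For a symmetric channel, the set selected in the setting \eqref{eq:lowend} gives the required code, by \eqref{eq:sc}.

\emph{General channels.} We follow \cite{HY}. Label the inputs by elements of $\F_q$, letting any unused label duplicate an input. Let $U$ have an optimal input distribution, and let $A$ be the output. Apply Lemma~\ref{lem:select} to $(U,A)$ in the setting \eqref{eq:lowend}, and to $U$ with no side information in the setting \eqref{eq:highend}. The intersection $\cI$ of the two selected sets has density at least $H(U)-H(U\mid A)-2\eps_N$, which is the required rate.

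Let $\bV=\bU M^{\otimes t}$ for $N$ independent copies of $U$. The encoder generates a vector one coordinate at a time. A coordinate in $\cI$ is a uniform message symbol. A coordinate $\bi\notin\cI$ is drawn from the conditional law of $V_\bi$ given the earlier coordinates, using shared randomness. The encoder sends this vector times $(M^{-1})^{\otimes t}$. The decoder reproduces the coordinates outside $\cI$ and guesses those in $\cI$ by successive cancellation. Both use the usual $O(N\log N)$ recursion.

Decoding can fail only if some guess is wrong given the true earlier coordinates. Under the law of $(\bV,\bA)$ this event has probability at most $qNe^{-L}$. The relative entropy of that law with respect to the law produced by the encoder and the channel is
\[
\ln q\sum_{\bi\in\cI}\big(1-H(V_\bi\mid\bV_{<\bi})\big)\le Ne^{-L}\ln q.
\]
By Pinsker's inequality, the failure probability is at most $qNe^{-L}+\sqrt{Ne^{-L}\ln q}$. This is at most $\exp(-N^\beta)$ for large $N$.

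\emph{Construction.} We need the entropies of all nodes to within $\zeta/4$, and we obtain them by degrading, as Tal and Vardy do \cite{TV}. At the root, and after each step, merge the values of the side information whose posteriors lie in the same cell of a grid of mesh $\delta$. Each posterior moves by at most $\delta$ in each coordinate, so the entropy rises by at most $C\sqrt\delta$.

Suppose that $W'$ is obtained from $W$ by merging, with entropy excess $e$. Then each child of $W'$ is obtained from the corresponding child of $W$ by merging. The excesses of the children are thus nonnegative and sum to $ke$, so each is at most $ke$. The error at every node is therefore at most $2CN\sqrt\delta$, and $\delta=c(\zeta/N)^2$ suffices. Each merged source has $N^{O(q)}$ values of side information, so each step takes $N^{O(qk)}$ operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
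(a) Since $D_i\le k$, we have $\Lambda(\theta)\le\theta$. Also $\min\{\rho_0,\theta\}-\theta\beta\le(1-\beta)\rho_0$. Now apply Theorem~\ref{thm:tradeoff} and Corollary~\ref{cor:strict}.

(b) Theorem~\ref{thm:lower} gives $\rho_0\le\frac12-(\ln c_*-o(1))/\ln k$ for every $M$. Theorem~\ref{thm:upper} gives the matching lower bound for flat $M$, and flat matrices exist by Lemma~\ref{lem:random}. Take reciprocals.

(c) The lower bound follows from Lemma~\ref{lem:random} and Theorem~\ref{thm:main}. For the upper bound we use the equality in Theorem~\ref{thm:tradeoff}. If $\theta\ge\theta_k$, then $\rho_0-\theta\beta\le\rho_k(\beta)+o(1/\ln k)$ by Theorem~\ref{thm:lower}. If $\theta\le\theta_k$, then Lemma~\ref{lem:distance}(b) gives
\[
\Lambda(\theta)-\theta\beta\le(1-\beta)\theta-\frac{\ln G(\theta)}{\ln k}+o(1/\ln k).
\]
Since $\ln G$ is Lipschitz on $[0,2/3]$, the main term increases with $\theta$ for large $k$. At $\theta=\theta_k$ it equals $\rho_k(\beta)+o(1/\ln k)$.
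\end{proof}

The upper bound in (c) uses the randomness of $M$ only through Lemma~\ref{lem:distance}(b). For any $M$, take the rows of $M^{-1}$ indexed by the $j$ largest partial distances. They generate a code of dimension $j$ whose minimum distance is at least the $j$-th largest $D_i$. So if the Gilbert--Varshamov bound is asymptotically tight for binary linear codes, then Lemma~\ref{lem:distance}(b) holds for every kernel. In that case \eqref{eq:rhok} is optimal among all binary kernels, up to $o(1/\ln k)$, for each fixed $\beta$.

\appendix

\section{Suction at the ends}

Parts (a) and (c) below are versions of bounds in \cite{KSU,MT}, and part (b) is a version of the dual bound in \cite{WD21}. We include the proofs, using the notation of Section~\ref{sec:structure}.

\begin{lemma}\label{lem:suction}
For every invertible $M$, every source $W$ and every $i\in[k]$:
\begin{enumerate}[(a)]
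\item $Z(W_i)\le(2qkZ(W))^{D_i}$;
\item $1-H(W_i)\le\big(Ck(1-H(W))\big)^{D_i'}$;
\item if $W$ is regular, then $Z(W_i)\ge Z(W)^{D_i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\pi$ be the posterior of $\bV_{\le i}$ given $\bA$, and let $e_i$ be the last unit vector of $\F_q^i$. For $d\ne0$,
\[
Z_d(W_i)=\E\sum_v\sqrt{\pi(v)\pi(v+de_i)},\qquad\text{while}\qquad
\E\sum_x\sqrt{P(x)P(x+y)}=\prod_jZ_{y_j}(W).
\]
Consider the vectors $y$ with $(yM)_{\le i}=de_i$, all of which lie in $K_{i-1}\setminus K_i$. By subadditivity of the square root, $Z_d(W_i)$ is at most the sum of $\prod_jZ_{y_j}(W)$ over these $y$. By Cauchy--Schwarz, it is at least each single term.

There are at most $(qk)^n$ vectors of weight $n$, so $Z(W_i)\le\sum_{n\ge D_i}(qkZ(W))^n$. This gives (a) when $qkZ(W)\le1/2$, and otherwise (a) is trivial. For a regular source $Z_d(W)=Z(W)$ for all $d\ne0$, so a vector $y\in K_{i-1}\setminus K_i$ of weight $D_i$ gives (c).

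For (b), we have $1-H_i\le i-H(\bV_{\le i}\mid\bA)$. Relative entropy is at most $\chi^2$-divergence, so the equality in \eqref{eq:parseval} gives
\[
(1-H_i)\ln q\le\sum_{y\in K_i^\perp\setminus\{0\}}\ \prod_j\E|\widehat p(y_j)|^2.
\]
Here $\widehat p(0)=1$. For $d\ne0$, Pinsker's inequality gives $\E|\widehat p(d)|^2\le\E\|p-\unif\|_1^2\le2(1-H)\ln q$. Sum over weights as in (a).
\end{proof}

\section{Standard inequalities}

\begin{lemma}\label{lem:basic}
The following hold for every source.
\begin{enumerate}[(a)]
\item $c\Pe\le H\le CZ$, and $\Pe\le qZ$, and $Z\le C\sqrt{\Pe}$.
\item $\Pr[\imath>s]\le q^{1-s}$ for all $s$, and $\sigma\le C\nu^{1/4}$.
\item Let $S$ be a sum of $k$ independent copies of $\imath$, and let $w=1+\sqrt{k\sigma}$. Then for $s\ge0$, and for all $z$ when $\sigma>0$,
\[
\Pr[|S-kH|\ge s]\le Ce^{-s/(8w)},\qquad
\big|\Pr[S>kH+z\sigma\sqrt k]-Q(z)\big|\le\frac C{\sigma^3\sqrt k}.
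\]
\item $\sigma^2-\nu\to0$ as $r\to0$, uniformly over sources.
\item If $W$ is regular, then $\sigma^2\ge\nu$ and the children of $W$ are regular.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $x^*$ maximize $p$, and put $e=1-p(x^*)$. Then $e\le-\ln p(x^*)\le h(p)\ln q$. The function $h$ is H\"older continuous with exponent $1/2$, so $h(p)\le C\sqrt e$. Since $p(x^*)\ge1/q$, both $e$ and $c\sqrt e$ are at most $\sum_{d\ne0}\sqrt{p(x^*)p(x^*+d)}$. Finally, $\sum_x\sqrt{p(x)p(x+d)}\le q\sqrt e$ for $d\ne0$. Take expectations.

(b) The values $x$ with $p(x)<q^{-s}$ have total probability at most $q^{1-s}$. In particular $\E e^{\imath/2}\le C$. Hence $\sigma^2\le\E\imath^2\le(\E\imath)^{1/2}(\E\imath^3)^{1/2}\le C\sqrt H$. Also
\[
\sigma^2\le\E(\imath-1)^2=\E\sum_xp(x)\log_q^2(qp(x))\le C\E\|p-\unif\|_1^2\le C(1-H).
\]
The middle inequality holds because the sum is bounded and vanishes to second order at the uniform distribution, and the last is Pinsker's inequality. Together these give $\sigma^2\le C\sqrt\nu$.

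(c) Let $X=\imath-H$ and $|\lambda|\le1/8$. By Cauchy--Schwarz and (b),
\[
\E e^{\lambda X}\le1+\lambda^2\E[X^2e^{|X|/8}]\le1+\lambda^2\sigma\big(\E[X^2e^{|X|/4}]\big)^{1/2}\le1+C\lambda^2\sigma.
\]
For $\lambda=\pm1/(8w)$ this gives $\E e^{\lambda(S-kH)}\le C$, and Markov's inequality proves the first bound. The second is the Berry--Esseen theorem, since $\E|X|^3\le C$.

(d) We have $\sigma^2-\nu=\E\imath^2-\E\imath=\E\kappa(p)$, where $\kappa(p)=\sum_xp(x)\log_q^2p(x)-h(p)$. The function $\kappa$ is continuous, and it vanishes when $h(p)\in\{0,1\}$. By compactness, for each $\eps>0$ there is $C_\eps$ with $|\kappa|\le\eps+C_\eps h(1-h)$. Hence $|\sigma^2-\nu|\le\eps+C_\eps r$.

(e) For an erasure source $\kappa(p)=0$. The posterior of $\bU$ is then uniform on an affine subspace, so the children are erasure sources too. For $q=2$ and $p=(u,1-u)$ with $0<u\le1/2$,
\[
\kappa(p)=u\log_2\frac1u\cdot\log_2\frac1{2u}-(1-u)\log_2\frac1{1-u}\cdot\log_2(2(1-u)).
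\]
We have $u\ln\frac1u\ge(1-u)\ln\frac1{1-u}$, because $\ln(1/x)/(1-x)$ is decreasing in $x$. We also have $\frac1{2u}\ge2(1-u)\ge1$. Hence $\kappa(p)\ge0$.
\end{proof}

\end{document}
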